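\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{sublem}[thm]{Sublemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\tw}{tw}
\newcommand{\Sp}{\mathbb S^3}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\mD}{\mathsf D}
\newcommand{\mS}{\mathsf S}
\newcommand{\mJ}{\mathsf J}
\newcommand{\eps}{\varepsilon}

\title{Embedding 2-complexes in 3-space\\ \Large Completion to a sphere of polynomial size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every 2-dimensional simplicial complex that embeds in 3-space has a subdivision that extends to a triangulated 3-sphere with polynomially many tetrahedra. On the way we determine, up to a polynomial, how many tetrahedra are needed to triangulate any closed orientable hyperbolic 3-manifold. The answer depends only on its volume and the complex lengths of its short geodesics.
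\end{abstract}

\section{Introduction}

Every planar graph can be completed to a triangulation of the 2-sphere of linear size. Many arguments about planar graphs begin with this step. We prove that one dimension higher there is a completion of polynomial size.

Carmesin \cite{Car} found a 3-dimensional version of Kuratowski's theorem. A simply connected locally 3-connected 2-dimensional simplicial complex embeds in 3-space if and only if it has no space minor from an explicit finite list $\mathcal Z$. Without simple connectivity, local information only provides a thickening of the complex, which is a 3-manifold with boundary. This boundary can be filled in infinitely many ways, and one has to find out whether some filling is $\Sp$.

Matou\v sek, Sedgwick, Tancer and Wagner \cite{MSTW} showed that this is decidable, with a running time exceeding a tower of exponentials. De Mesmay, Rieck, Sedgwick and Tancer \cite{MRST} showed that it is NP-hard. Adiprasito and Pat\'akov\'a \cite{AP} proved that a piecewise linearly embedded complex always extends to a triangulation of the ambient manifold. The only published bound on the size of such an extension that we know of is the one implicit in \cite{MSTW}. Our main result is the following.

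\begin{thm}\label{main}
There is a polynomial $p$ such that the following are equivalent for every 2-dimensional simplicial complex $C$ with $n$ simplices.
\begin{itemize}
\item $C$ embeds in 3-space;
\item a subdivision of $C$ is a subcomplex of a simplicial 3-sphere with at most $p(n)$ simplices.
\end{itemize}
\end{thm}

The 2-skeleton of a simplicial 3-sphere is simply connected and locally 3-connected. So Theorem~\ref{main} and \cite{Car} give a characterisation for all complexes.

\begin{cor}\label{kura}
A 2-dimensional simplicial complex with $n$ simplices embeds in 3-space if and only if it has a subdivision contained in a simply connected locally 3-connected 2-dimensional simplicial complex that has at most $p(n)$ simplices and no space minor from $\mathcal Z$.
\end{cor}

The sphere in Theorem~\ref{main} is written out tetrahedron by tetrahedron, and this is much more than having a short description of an embedding. A solid torus glued in with $a$ Dehn twists is described by $\log a$ bits, but in general needs about $a$ tetrahedra. Normal surface theory and linear algebra bound $a$ only exponentially. We therefore have to prove that a small triangulation cannot hide a large twist. This leads to our second result.

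Write $\Delta(M)$ for the least number of tetrahedra in a triangulation of $M$. Let $\gamma$ be a primitive closed geodesic in a hyperbolic 3-manifold, with rotation angle $\theta$ and with length $\ell$ below a fixed Margulis constant. In the tree dual to the Farey tessellation of the upper half plane, let $\tw(\gamma)$ be the distance from a triangle containing $(\theta+i\ell)/2\pi$ to the nearest triangle with a vertex at $\infty$. Roughly, this is the sum of the continued fraction coefficients of $\theta/2\pi$ up to denominator $\ell^{-1/2}$.

\begin{thm}\label{complexity}
There is a polynomial $p$ such that for every closed orientable hyperbolic 3-manifold $M$, each of the two numbers
\[
\Delta(M)\qquad\text{and}\qquad \vol(M)+\sum_\gamma \tw(\gamma)
\]
is at most $p$ of the other.
\end{thm}

Lackenby and Purcell determined $\Delta$ up to a constant factor for elliptic and Sol manifolds \cite{LP2}, and for fibred hyperbolic manifolds with constants depending on the fibre \cite{LP1}. Jackson \cite{Jac} did so for Seifert manifolds with boundary. Cha \cite{Cha} introduced the use of Cheeger--Gromov invariants for lower bounds on $\Delta$. One such invariant sees only a signed sum of all twists. Our new step is to separate the twists by varying the coefficient group.

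\medskip
{\bf Outline.} Section~\ref{s:tools} collects tools. In Section~\ref{s:twist} we bound twists and prove Theorem~\ref{complexity}. In Section~\ref{s:tori} we deduce Theorem~\ref{main} for thickenings bounded by tori. The remaining work is to remove boundary components of higher genus. As in \cite{MSTW}, we repeatedly attach a disc along a short curve, which we find in Section~\ref{s:short}. Done naively, each step multiplies the size. In Section~\ref{s:genus} we avoid this by measuring size with hyperbolic volume, which changes only additively, and by rebuilding the triangulation from the geometry after each step.

\medskip
All 3-manifolds are compact, orientable and piecewise linear. A 3-manifold is \emph{toral} if its boundary consists of tori or is empty. Triangulations are given by face pairings, and their \emph{size} is the number of tetrahedra. We write $\poly(\cdot)$ for a bound by an absolute polynomial and $c$ for small absolute positive constants. \emph{Hyperbolic} manifolds have finite volume, and lengths on a cusp are measured on the boundary of its Margulis neighbourhood. A surface, possibly one-sided, is \emph{incompressible} if it has no compressing disc. We write $DB$ for the double of $B$, and $i(\cdot,\cdot)$ for the geometric intersection number. We use geometrisation and the characteristic submanifold theory freely.

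\section{Tools}\label{s:tools}

This section states the main results that we quote and proves four short lemmas. The \emph{weight} of a normal surface is its number of intersections with the edges.

\begin{fact}\label{normal}
Let $Y$ have a triangulation of size $n$.
\begin{enumerate}[(a)]
\item The spheres of a prime decomposition can be chosen normal. If $Y$ is irreducible and boundary-irreducible, every system of essential annuli and tori is isotopic to a normal one \cite{Mat}.
\item If $Y$ is irreducible, a normal system of discs of weight $2^{\poly(n)}$ cuts it into boundary-irreducible manifolds \cite{JT}.
\item Let $Y$ be irreducible and boundary-irreducible. The annuli and tori of its characteristic decomposition are isotopic to a normal surface of weight $2^{\poly(n)}$ \cite{Mij}. If $Y$ contains an essential annulus, it contains one of weight $2^{\poly(n)}$ \cite{JO,JT}.
\end{enumerate}
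\end{fact}

The next lemma is a standard use of parallelity bundles; compare \cite{Lcert}.

\begin{lem}\label{cut}
Let $S$ be a two-sided normal surface of weight $w$ in a triangulation of $Y$ of size $n$. Assume that it has $\poly(n)$ components, all spheres, discs, annuli or tori. Then $Y$ cut along $S$ has a triangulation of size $\poly(n)$ in which the copies of $S$ are subcomplexes. Its boundary edges have length at most $w\cdot\poly(n)$ in the old cell structure of $S\cup\partial Y$. If $S$ is closed, then on $\partial Y$ it subdivides the old triangulation.
\end{lem}

\begin{proof}
The normal discs cut the tetrahedra into cells. All but $O(n)$ of them lie between parallel discs, and these form an $I$-bundle. Its horizontal boundary is a subsurface of the copies of $S$, bounded by parts of $\partial S$ and by $O(n)$ arcs next to the other cells. So its base has Euler characteristic at least $-\poly(n)$. Triangulate the base with $\poly(n)$ triangles so that those arcs are edges. Using a spanning tree of the old cell structure, we can make each edge a concatenation of $\poly(n)$ tree paths and old edges. Now triangulate the resulting prisms and the other cells by coning.
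\end{proof}

For toral $Y$, let $\vol(Y)$ be the total volume of the hyperbolic pieces of its geometric decomposition. In general put $\vol(B)=\frac12\vol(DB)$.

\begin{fact}\label{volume}
\begin{enumerate}[(a)]
\item Volume is at most twice the size of any triangulation. It is additive under cutting along spheres, discs and incompressible tori. It does not increase under Dehn filling or gluing of boundary tori \cite{Th,Soma}.
\item If $R$ is a union of disjoint incompressible pairs of pants properly embedded in a toral $Y$, then $\vol(Y)$ is half the volume of the manifold obtained by cutting along $R$ and doubling along the copies of $R$.
\item For each $\ell_0$ there is $\delta>0$ such that filling a cusp of a hyperbolic manifold along a slope of length at most $\ell_0$ lowers the volume by at least $\delta$.
\item Removing a geodesic link of total length $\ell\le c$ from a hyperbolic manifold gives a hyperbolic manifold and raises the volume by $O(\ell)$ \cite{FPS,HK}.
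\item If $G$ is hyperbolic with geodesic boundary, and $Q\subseteq\partial G$ is a union of disjoint simple closed geodesics of total length $\ell$, then $\vol(DG-Q)\le\vol(DG)+\pi\ell$ \cite{Bri}.
\item Let $G$ be hyperbolic of volume at most $v$. It may have geodesic boundary, with no arc perpendicular to it at both ends shorter than $\eps$. Remove the Margulis cusps and the Margulis tubes around geodesics shorter than $\eps$. The rest has a triangulation of size $\poly(v,1/\eps)$, in which curves of length $\ell$ on the boundary are homotopic there to edge paths of length $(\ell+1)\poly(v,1/\eps)$ \cite{Th,KR}.
\end{enumerate}
\end{fact}

Part (b) holds because the pants can be moved off the decomposing spheres and tori, and are totally geodesic in the hyperbolic pieces \cite{Ada}. For (c), take a multiple of the slope with normalised length between $8$ and $8+O(\ell_0)$. By \cite[Theorems 1.2 and 5.12]{HK}, the orbifold filling along it is hyperbolic and has lost a definite amount of volume. A $d$-sheeted manifold cover of this orbifold maps with degree $d$ onto the filled manifold. So (c) follows from the degree inequality for simplicial volume.

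We fix a constant $\ell_0\ge7$, whose value is specified after Lemma~\ref{tight}, and a corresponding $\delta\le1$. The next lemma is Basmajian's area argument \cite{Bas}.

\begin{lem}\label{collar}
Let $G$ be hyperbolic with geodesic boundary of area at most $2\pi g$. There is $\rho\ge c/g$ such that no arc perpendicular to $\partial G$ at both ends is shorter than $\rho$, and the half-ball of radius $\rho$ at any point in the thick part of the surface $\partial G$ is embedded and meets $\partial G$ only in its flat face.
\end{lem}

\begin{proof}
In the universal cover, project all other boundary planes orthogonally to a boundary plane $\Pi$. The images are disjoint discs and horodiscs. Each disc embeds in $\partial G$, and so does each horodisc modulo its parabolic stabiliser. If another plane comes within $2\rho$ of $x\in\Pi$, then its image contains the ball of radius $\log(1/\rho)-O(1)$ about $x$. For a disc this forces $c/\rho\le2\pi g$. For a horodisc it forces the injectivity radius of $\partial G$ at $x$ to be $O(g\rho)$. Take $\rho$ to be a small multiple of $1/g$.
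\end{proof}

\begin{lem}\label{drill}
Let $G$ be hyperbolic of volume at most $v$, and let $\eps\le c(v+1)^{-3}$. If $G$ has geodesic boundary, assume also $\eps\le c/g$. Remove all interior closed geodesics shorter than $\eps$, pass to the new hyperbolic metric, and repeat. This stops after $O(v+1)$ rounds and raises the volume by $O((v+1)^2\eps)<\delta/2$. If $G$ has no geodesic boundary, all resulting meridians are longer than $\ell_0$.
\end{lem}

\begin{proof}
Margulis tubes and cusps have volume at least $c$. So each round removes $O(v+1)$ geodesics, and there are $O(v+1)$ rounds, as each adds a cusp. Apply Fact~\ref{volume}(d). If there is geodesic boundary, apply it to the double, whose short geodesics do not cross $\partial G$ by Lemma~\ref{collar}. A meridian of length at most $\ell_0$ would contradict Fact~\ref{volume}(c).
\end{proof}

\begin{lem}\label{inject}
Let $N$ be hyperbolic. For each cusp $T$ let $\Lambda_T\le\pi_1T$ be a subgroup whose non-trivial elements are longer than $6$. Then each $\pi_1T/\Lambda_T$ injects into the quotient of $\pi_1N$ by the normal closure of all the $\Lambda_T$.
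\end{lem}

\begin{proof}
Otherwise a connected planar surface $P$ maps to $N$ with its boundary on the cusps, so that one boundary curve is outside its group $\Lambda_T$ and the other $k$ are non-trivial elements of theirs. Take $k$ minimal; then $k\ge1$. No essential simple closed curve of $P$ is null-homotopic, as we could cap it off. No essential simple arc is homotopic into a cusp, as cutting along it leaves a component with the same properties and smaller $k$. By the length estimate of Agol and Lackenby \cite{Ago,Lword}, the total length of $\partial P$ is at most $6|\chi(P)|=6(k-1)$. This is a contradiction.
\end{proof}

\section{Twists}\label{s:twist}

In this section we prove Proposition~\ref{diagram}, which is used in Section~\ref{s:tori}, and deduce Theorem~\ref{complexity}. Let
\[
\mD=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
\mS=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
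\mJ=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
The \emph{length} of a matrix in $GL_2(\Z)$ is its word length in these generators. Its \emph{bit size} is the logarithm of its largest entry. Fix $\eps>0$. A \emph{block} is one of the following, with the stated basis on each boundary torus:
\begin{itemize}
\item a solid torus, with the meridian as first basis vector;
\item a \emph{product block}, that is, a pair of pants times a circle, with the fibre as first and a boundary curve of the pants as second basis vector;
\item a hyperbolic manifold with no closed geodesic shorter than $\eps$, with a shortest basis.
\end{itemize}
A \emph{diagram} is a finite forest of blocks. Each edge pairs two boundary tori and is labelled by a gluing matrix. Each unpaired torus is labelled by a matrix specifying a basis. The diagram \emph{represents} the connected sum of the manifolds glued from its components. Its \emph{size} is the sum of the number of blocks, their volumes and the lengths of all labels. A diagram of size $m$ gives a triangulation of size $\poly(m,1/\eps)$, by Fact~\ref{volume}(f) and by layering tetrahedra on the tori.

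\begin{prop}\label{diagram}
Let $Y$ be a connected toral manifold that is hyperbolic or embeds in $\Sp$. Let it have a triangulation of size $n$, with a basis of length at most $n$ on each boundary torus. Let $v\ge\vol(Y)$ and $\eps\le c(v+1)^{-3}$. Then $Y$, with these bases, is represented by a diagram of size $\poly(n,1/\eps)$ and volume at most $\vol(Y)+\delta/2$. If $Y$ is hyperbolic, the blocks are the manifold of Lemma~\ref{drill} and solid tori.
\end{prop}

We first bound bit sizes and then improve this to lengths. The idea of the following proof is due to Agol and Liu \cite{AL}.

\begin{lem}\label{bits}
Let $Y$ be hyperbolic with a triangulation of size $n$. A closed edge path $a$ of length at most $n$ in $\partial Y$ has geometric length $2^{\poly(n)}$ on its cusp. The meridian of a Margulis tube has length $2^{\poly(n)}$ on the boundary of the tube.
\end{lem}

\begin{proof}
Let $V$ be the cusp or the tube. We may assume that a tube has radius at least $2$ and that the triangulation is simplicial.Homotope the inclusion of $Y$ to a map $f$ in general position that is geodesic on simplices and sends $\partial Y$ deep into the cusps. The triangles have total area $O(n)$. By the coarea formula we can shrink $V$ by a distance at most $1$ so that the 2-skeleton meets $f^{-1}(\partial V)$ in total length $O(n)$.

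The lifts of $V$ are disjoint convex sets. They cut out convex cells from the simplices, and these give $f^{-1}(V)$ a cell structure relative to $f^{-1}(\partial V)$. Consider the boundary matrix from 2-cells to 1-cells. In each triangle only $O(1)$ cells meet all three sides. So all but $O(n)$ columns have at most two non-zero entries, equal to $\pm1$; call these columns ordinary. In the cusp case add $a$ as a further column.

The \emph{frontier} of a 2-chain is the part of its boundary on $f^{-1}(\partial V)$. The map $f$ has degree one. So the preimage of a meridian disc, or of the annulus in $V$ over $a$, yields an integral dependence among the columns whose frontier is non-zero in $H_1(\partial V)$. This dependence is a rational combination of minimal ones. Hence some minimal dependence has non-zero frontier, which is then a non-zero multiple of the meridian or of $a$.

The ordinary columns of a minimal dependence form the incidence matrix of a signed graph with $O(n)$ components and $O(n)$ independent cycles. Their minors are therefore $0$ or $\pm2^k$ with $k=O(n)$. Expanding along the other columns and using Cramer's rule, we see that the dependence has entries $2^{O(n)}$. So its frontier has length $2^{O(n)}$.
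\end{proof}

A closed 3-manifold $M$ and a homomorphism $\varphi$ from $\pi_1M$ to any group have a \emph{Cheeger--Gromov invariant} $\rho(M,\varphi)$. It is unchanged when the group is enlarged. If $(M,\varphi)$ bounds a 4-manifold, it is the $L^2$-signature minus the ordinary signature. Cha \cite{Cha} proved that
\begin{equation}\label{cha}
|\rho(M,\varphi)|=O(\Delta(M))\quad\text{uniformly in $\varphi$.}
\end{equation}

\begin{lem}\label{rho}
Let $M$ be closed with a triangulation of size $n$. Suppose that $M$ is the union of solid tori $V_j$ and a manifold $M_0$ with a triangulation of size $m$. Suppose that $V_j$ has meridian $\mu_j+a_j\lambda_j$, where $(\mu_j,\lambda_j)$ is a basis of length at most $m$ and $\lambda_j$ has infinite order in $\pi_1M$. Then there are numbers $s_j=\pm a_j$ such that for every $\varphi$
\[
\Bigl|\sum_j \frac{s_j}{k_j^2}\Bigr|\le E:=\poly(n,m)\Bigl(1+\max_j\sqrt{|a_j|}\Bigr).
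\]
Here $k_j$ is the order of $\varphi(\lambda_j)$, and terms with $k_j=\infty$ are zero.
\end{lem}

\begin{proof}
Let $t_j=\lfloor\sqrt{|a_j|}\rfloor$, and let $X_j$ be the exterior of the $(t_j,t_j+1)$ torus knot or of its mirror image. It has a triangulation of size $O(t_j+1)$ in which the meridian and the Seifert fibre have bounded length. The fibre differs from the longitude by $\pm t_j(t_j+1)$ meridians.

Replace $V_j$ by $X_j$, gluing the meridian of the knot to $\lambda_j$ and its longitude to the meridian of $V_j$. For the right choice of mirror image, the fibre is glued to $\mu_j+O(t_j+1)\lambda_j$. So the resulting manifold $M'$ has $\Delta(M')\le E$. The map $\varphi$ extends over $X_j$ through $\pi_1X_j\to\Z=\pi_1V_j$.

Consider one replacement, and let $R$ be the rest of the manifold. The closed manifolds $R\cup V_j$, $R\cup X_j$ and $V_j\cup X_j$ together bound a 4-manifold that retracts to $R\cup V_j\cup X_j$, glued along one torus. By the Mayer--Vietoris sequence, its second homology modulo the image of the boundary has dimension at most $2$, for ordinary and for $L^2$ coefficients. So both signatures are at most $2$ in absolute value. Thus the replacement changes $\rho$ by $\pm\rho(V_j\cup X_j,\varphi)+O(1)$.

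The manifold $V_j\cup X_j$ is the zero surgery on the knot. Its invariant is the average of the Levine--Tristram signature over the $k_j$-th roots of unity, or over the circle if $k_j=\infty$ \cite{COT,CO}. By the lattice point formula for torus knots \cite{Lit}, the signature at $e^{2\pi i x}$ is $\pm2t_j^2x(1-x)+O(t_j+1)$ for $0\le x<1$. The average of $x(1-x)$ is $(1-k_j^{-2})/6$. Applying \eqref{cha} to $M$ and $M'$ gives
\[
\Bigl|\sum_j s_j(1-k_j^{-2})\Bigr|=O(E),
\]
with signs independent of $\varphi$. Subtract the same inequality for the identity homomorphism.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{diagram}]
In this proof `polynomial' means $\poly(n,1/\eps)$. By Lemma~\ref{cut} we may assume that $Y$ is irreducible, and also that it is not $\Sp$. We use the theorem of \cite{LP2} that $\Delta(L(p,q))$ is at least $c$ times the sum of the continued fraction coefficients of $p/q$. It settles the case that $Y$ is a solid torus, by filling along each of the two basis curves. So assume that $Y$ is boundary-irreducible.

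\begin{sublem}\label{sub:bits}
$Y$ has a diagram with polynomially many blocks and labels of polynomial bit size. The solid tori around singular Seifert fibres have labels of polynomial length.
\end{sublem}

\begin{proof}
Cut along the JSJ tori. By Fact~\ref{normal}(c) and Lemma~\ref{cut}, the pieces have triangulations of polynomial size, and short bases in them are related by matrices of polynomial bit size. So it suffices to treat one piece. For $T^2\times I$ use homology and Cramer's rule.

Drill a hyperbolic piece as in Lemma~\ref{drill}. After each round, Fact~\ref{volume}(f) gives a triangulation of polynomial size. By Lemma~\ref{bits} the previous bases and the new meridians have polynomial bit size in it. There are polynomially many rounds, and one more use of Lemma~\ref{bits} passes to shortest bases.

Any other piece is Seifert fibred. As it lies in $\Sp$, its base orbifold is planar and hyperbolic, with at most two cone points. Cut off the singular fibres along normal vertical annuli. By Lemma~\ref{cut} the resulting solid tori have triangulations of polynomial size in which the fibre is simplicial. Filling along the fibre and applying \cite{LP2} shows that the normalised Seifert invariants have polynomial continued fraction sums.

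By Fact~\ref{normal}(c), the fibre has polynomial bit size on one boundary torus. If there are several boundary tori, each injects in rational homology, so the same holds on all of them by Cramer's rule. Choose dual curves of polynomial bit size. Their sum is a rational multiple of the fibre in homology, and this multiple is the Euler number. So it also has polynomial bit size.
\end{proof}

Glue a figure-eight knot exterior to each boundary torus of $Y$, matching its shortest basis with the given one. This gives a closed manifold $M$ with $\Delta(M)\le\poly(n)$. Its \emph{pieces} are the knot exteriors and the hyperbolic and Seifert pieces of $Y$, where $T^2\times I$ is not counted as a piece.

Consider a label on a torus between two pieces, or between a hyperbolic block and a solid torus. Let $\lambda_0$ and $\mu$ be the first basis vectors on its two sides; in the second case $\mu$ is the meridian. If these slopes differ, Euclid's algorithm gives distinct slopes $\lambda_0,\dots,\lambda_r,\lambda_{r+1}=\mu$, of which consecutive ones meet once. The numbers $q_j=i(\lambda_j,\mu)$ satisfy
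\[
q_0>\dots>q_r=1,\qquad q_{j-1}=a_jq_j+q_{j+1}\quad(1\le j\le r).
\]
The label is a product of matrices of bounded length and one power of the Dehn twist along each of these slopes. If $\lambda_0=\mu$, there is a single such power.

Discard the twists along meridians of solid tori. For each Seifert piece, collect all twists along its fibre into one. We call the remaining curves \emph{twisting curves}; there are polynomially many. Each power of a twist is a surgery on a copy of its curve in a collar of the torus. So $M$ is as in Lemma~\ref{rho}, with $m$ polynomial and with the exponents as the numbers $a_j$. The twisting curves have infinite order by Lemma~\ref{inject}, as all meridians of drilled curves are longer than $6$.

It remains to bound the exponents. We construct homomorphisms $\varphi$ by taking quotients of the groups of the pieces. If matching quotients of the torus groups inject on both sides, these quotients form a tree of groups, and each of them injects into its fundamental group.

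\begin{sublem}\label{sub:torus}
If a twisting curve $\lambda$ is a Seifert fibre or lies on a torus between two pieces, its exponent is $O(E)$.
\end{sublem}

\begin{proof}
Fix a constant $K\ge7$ such that $K$ times any slope on any cusp is longer than $6$. Kill $K\lambda$ on the torus containing $\lambda$, or on all boundary tori of its Seifert piece if it is a fibre. In hyperbolic pieces the quotients of the torus groups inject by Lemma~\ref{inject}, and cores of drilled tubes keep infinite order. In an affected Seifert piece there are two possibilities. Either we divide by a central power of the fibre, or one boundary circle of the base becomes a cone point of order at least $7$. In the second case the base stays hyperbolic, since its Euler characteristic was at most $-1/6$. In both cases the quotients of the torus groups inject.

So $\lambda$ gets order $K$ and all other twisting curves keep infinite order. Apply Lemma~\ref{rho}.
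\end{proof}

\begin{sublem}\label{sub:tube}
The exponents of the curves $\lambda_0,\dots,\lambda_r$ around a drilled tube are at most $E\cdot\poly(n,1/\eps)$.
\end{sublem}

\begin{proof}
Only boundedly many non-zero classes $w$ on this cusp have length at most $6$, and $i(w,\mu)\ne0$ for each of them. By Sublemma~\ref{sub:bits} there is a prime $p$ of polynomial size that divides none of these numbers and none of the $q_j$.

For $e$ prime to $p$, kill all classes whose intersection number with $\mu$ is divisible by $pe$. By Lemma~\ref{inject}, the curve $\lambda_j$ gets order $pe/\gcd(e,q_j)$, and all twisting curves elsewhere keep infinite order. Hence
\[
\Bigl|\sum_j s_j\gcd(e,q_j)^2\Bigr|\le p^2e^2E.
\]
We have $\gcd(e,q)^2=\sum_{d\mid e,\ d\mid q}J(d)$, where $J(d)=d^2\prod_{l\mid d}(1-l^{-2})$ with $l$ prime. Moreover $J(d)\ge d^2/\zeta(2)$ and $\sum_{e\mid d}e^2\le\zeta(2)d^2$. So M\"obius inversion over the divisors of $q_i$ gives
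\begin{equation}\label{divisors}
\Bigl|\sum_{j\,:\,q_i\mid q_j}s_j\Bigr|\le E':=3p^2E\qquad\text{for every $i$.}
\end{equation}

The multiples of $q_i$ among the $q_j$ are sparse. Suppose that $j<j'$ and that $q_i$ divides $q_j$ and $q_{j'}$. Then $\lambda_j$ and $\lambda_{j'}$ lie in a common sublattice of index $q_i$, so $i(\lambda_j,\lambda_{j'})\ge q_i$. The recurrence gives $q_j\ge i(\lambda_j,\lambda_{j'})\,q_{j'-1}$, and thus $q_j\ge q_iq_{j'}$. Therefore the $h$-th smallest multiple of $q_i$ among the $q_j$ is at least $q_i^h$.

Put $x_i=\log_2q_i$. We claim that $|s_i|\le3E'(x_0/x_i)^2$ for $i<r$. Indeed, by \eqref{divisors} and induction on $i$,
\[
|s_i|\le E'+3E'\Bigl(\frac{x_0}{x_i}\Bigr)^2\sum_{h\ge2}\frac1{h^2}\le3E'\Bigl(\frac{x_0}{x_i}\Bigr)^2 .
\]
As $x_0$ and $r$ are polynomial, this bounds $s_i$ for $i<r$, and then \eqref{divisors} bounds $s_r$.
\end{proof}

So the largest exponent $a$ satisfies $|a|\le\poly(n,1/\eps)(1+\sqrt{|a|})$. Hence it is polynomial, and so are the lengths of all labels. The volume bound comes from Lemma~\ref{drill}.
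\end{proof}

\begin{proof}[Proof of Theorem~\ref{complexity}]
Let $v=\vol(M)\le2\Delta(M)$ and $\eps=c(v+2)^{-3}$. Geodesics of length at least $\eps$ contribute $O(v/\eps)$ to the sum. Remove the Margulis tubes around the others to get $M^\circ$, triangulated as in Fact~\ref{volume}(f).

The boundary of a tube of radius $R$ is a flat torus of modulus $(\theta+i\ell\coth R)/2\pi$, with the meridian corresponding to $\infty$. This point is at bounded hyperbolic distance from $(\theta+i\ell)/2\pi$. The torus has injectivity radius at least $c$ and area $O(v)$. So the Farey triangles containing the two points are at distance $O(v)$ in the dual tree. The vertices of the first are the three shortest slopes. Hence, up to a constant factor and an error $O(v)$, the number $\tw(\gamma)$ is the least length of a gluing matrix for the tube in a shortest basis of its boundary.

Layering tetrahedra now gives the upper bound on $\Delta(M)$. For the lower bound, apply Proposition~\ref{diagram} to $M$, and to $M^\circ$ with these bases. The two diagrams have the same hyperbolic block. Comparing their labels bounds the lengths of the gluing matrices by $\poly(\Delta(M))$.
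\end{proof}

\section{Torus boundaries}\label{s:tori}

The aim of this section is the following special case of Theorem~\ref{main}. Filling along short slopes one after another is a familiar strategy; see for example \cite{RY}.

\begin{prop}\label{toral}
If a connected toral manifold $Z$ embeds in $\Sp$, then any triangulation of $Z$ of size $n$ has a subdivision that extends to a triangulation of $\Sp$ of size $\poly(n)$.
\end{prop}

\begin{lem}\label{blowdown}
Let $W$ be a word of length $m$ in $\mD^{\pm1}$, $\mS^{\pm1}$, $\mJ$ and letters $\mD^{\pm x}$ for distinct integer unknowns $x$. Every solution of $W=\pm I$ satisfies a system of $O(m)$ linear equations, all of whose integer solutions solve $W=\pm I$. Each unknown occurs in at most one equation, with coefficient $\pm1$, and the constants are $O(m)$.
\end{lem}

\begin{proof}
We work up to sign and conjugation. Conjugation by $\mJ$ inverts $\mD$ and $\mS$, so we can eliminate $\mJ$. If no $\mS$ remains, the equation is linear. Otherwise it reads $\mD^{y_1}\mS\cdots\mD^{y_r}\mS=\pm I$, with affine forms $y_i$ in disjoint sets of unknowns.

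If all $|y_i|\ge2$, the lower left entries of the partial products increase in absolute value, which is impossible. So some $y_i$ is $0$ or $\pm1$ at the given solution. Record this equation and apply $\mS\mS=-I$ or $\mS\mD^{\pm1}\mS=\pm\mD^{\mp1}\mS\mD^{\mp1}$. This lowers the number of letters $\mS$. Repeat.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{toral}]
By Fox's re-embedding theorem \cite{Fox}, some Dehn filling of $Z$ is $\Sp$. Let $v=2n+1$ and $\eps=c(v+1)^{-3}$. Take the diagram of $Z$ from Proposition~\ref{diagram} and add the filling solid tori. Their labels are products of a known matrix and a matrix $G_i$ over which we have no control.

We simplify this diagram. Suppose that a solid torus is glued to a block $Y$, with its meridian along the slope $\alpha$. There are four moves.
\begin{enumerate}
\item If $Y$ is a solid torus whose meridian meets $\alpha$ once, delete both blocks.
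\item If $Y$ is a product block and $\alpha$ is the fibre, replace both blocks by two solid tori whose meridians are the fibres on the other two tori.
\item If $Y$ is a product block and $\alpha$ meets the fibre once, then the two blocks form $T^2\times I$. Delete them and merge the two other edges.
\item If $Y$ is hyperbolic and $\alpha$ has length at most $\ell_0$, replace both blocks by the diagram that Proposition~\ref{diagram} gives for their union.
\end{enumerate}
No move changes the property of representing $\Sp$.

Some move applies to every non-empty diagram of $\Sp$. Otherwise no two solid tori are adjacent, so we can absorb each solid torus into its neighbour. Each resulting manifold has non-trivial fundamental group and incompressible boundary. For hyperbolic blocks this is Lemma~\ref{inject}. For product blocks it holds because all added fibres are singular. So the fundamental group of a component is non-trivial, a contradiction.

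In move 4 the union has a triangulation of size $\poly(n)$ by Fact~\ref{volume}(f), so the new diagram has size $\poly(n)$. The move lowers the total volume by at least $\delta/2$, so it occurs $O(n)$ times. The other moves lower the number of product blocks, or keep it and lower the number of blocks. So we reach the empty diagram in $\poly(n)$ moves.

Now we follow the same moves with the $G_i$ as unknowns of fixed determinant. The hypothesis of a move is an equation for the label $A$ of the edge at the solid torus:
\[
A=\pm\mD^xC\mD^y\ \text{ in moves 1 and 3},\qquad A=\pm C\mD^y\ \text{ in moves 2 and 4}.
\]
Here $x$ and $y$ are new integer unknowns, and $C$ is a constant matrix of length $\poly(n)$. In move 3 the merged label is the product of the two old labels with $\mD^{\pm x}$ and bounded constants between them. In move 4 the surviving labels are multiplied by constants of length $\poly(n)$. So all labels are words of length $\poly(n)$ in the generators, the $G_i^{\pm1}$ and letters $\mD^{\pm x}$. Any solution of all the equations makes all moves valid, and so gives a filling of $Z$ that is $\Sp$.

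Each $G_i$ occurs in exactly one equation. Put the equations containing some $G_i$ aside, and apply Lemma~\ref{blowdown} to the others. Only an unknown $x$ from move 3 can occur twice: in its own equation and in one later equation. Each equation passes on at most one such unknown. So the incidence graph between the linear equations and the unknowns is a forest, and the coefficients are $\pm1$. The linear system is therefore totally unimodular. As it is solvable, it has an integer solution bounded by the sum of the absolute values of its constants, which is $\poly(n)$.

Set all remaining integer unknowns to zero. In each equation put aside, set all but one of the $G_i$ equal to $I$ or $\mJ$, and solve for the last one. Then every $G_i$ has length $\poly(n)$. So the filling can be triangulated by adding $\poly(n)$ tetrahedra to $Z$.
\end{proof}

\section{Short meridians}\label{s:short}

In this section we prove Lemma~\ref{key}, which lets us lower the genus of the boundary at a price that depends only on the genus.

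Let $\partial^+B$ be the union of the boundary components of $B$ of genus at least two. Let $g(B)=-\chi(\partial^+B)$, and let $\kappa(B)$ be $g(B)$ minus the number of components of $\partial^+B$. A \emph{marking} is a pants decomposition of $\partial^+B$. A \emph{chunk} is a connected submanifold $B\subseteq\Sp$ with $\partial^+B\ne\emptyset$ and no boundary spheres. Let $\hat B$ be $B$ together with its complementary regions that are bounded by tori. Each of these is a solid torus or a non-trivial knot exterior. A chunk is \emph{simple} if it is irreducible, boundary-irreducible and atoroidal.

Fix a simple chunk $B$. Put $M=\hat B$, $\Sigma=\partial M$ and $g=g(B)$, and let $H$ be the closure of $\Sp-M$. A \emph{meridian} is an essential simple closed curve in $\Sigma$ that bounds a disc in $H$. A system $A$ of essential annuli cuts $B$ into parts of three kinds:
\begin{itemize}
\item \emph{guts}, which are hyperbolic with geodesic boundary once $A$ and the boundary tori are removed; we call these tori \emph{cusps};
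\item \emph{windows}, which are $I$-bundles over surfaces of negative Euler characteristic, with horizontal boundary in $\Sigma$;
\item \emph{cores}, which are solid tori, or copies of $T^2\times I$ with one torus in $\partial B$, and which meet $\Sigma$ in annuli.
\end{itemize}
We arrange that each annulus of $A$ has a core on exactly one side, and that the windows are maximal.

The \emph{filled core} of a core is the core together with the complementary region at its torus, if there is one. Let $r$ be the number of annuli of $A$ on it. Let $p$ be the intersection number of a meridian of the filled core with the central curve of such an annulus, and $p=\infty$ if it is not a solid torus. A core that is a solid torus has $rp\ge2$, and it is adjacent to the guts if $rp=2$. A core is \emph{exceptional} if it is $T^2\times I$ and $rp\le2$. A cusp is \emph{short} if its complementary region is a solid torus whose meridian has length at most $\ell_0$.

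A marking is \emph{standard} if it consists of the following curves:
\begin{itemize}
\item the central curves of the annuli in which the cores meet $\Sigma$;
\item a pants decomposition of the geodesic boundary of the guts by geodesics of length $O(g)$, including all those shorter than $1$ (this exists by Bers's theorem \cite{Bus});
\item for each window, the preimage of curves that cut its base into pairs of pants and M\"obius bands.
\end{itemize}
We fix the curves of the first two kinds and call their union $L_0$.

\begin{lem}\label{key}
If $B$ has no exceptional core and no short cusp, then there is a standard marking $L$ for which one of the following holds.
\begin{enumerate}
\item Some meridian meets $L$ in $2^{\poly(g)}$ points.
\item There is a submanifold $U\subseteq H$ containing a collar of $\Sigma$ such that $\kappa(M\cup U)<\kappa(M)$, and $U$ has a triangulation of size $\poly(g)$ in which $L$ is simplicial.
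\end{enumerate}
\end{lem}

For the rest of this section we assume that $B$ has no exceptional core. Let $H^+$ be $H$ together with the solid tori complementary to cusps, and let $M^-$ be the closure of $\Sp-H^+$. No guts piece, window or filled core has an essential disc meeting $A$ in at most one arc. So the usual innermost disc and outermost arc argument shows that $\partial M^-$ is $\pi_1$-injective in $M^-$ and that the annuli $A$ are essential in $M^-$.

A map $(P,\partial P)\to(M^-,\partial M^-)$ from a connected planar surface other than a disc is \emph{tight} if no essential simple closed curve is null-homotopic and no essential simple arc is homotopic into $\partial M^-$. Without windows and cores, the following estimate goes back to Lackenby \cite{Lhandle}.

\begin{lem}\label{tight}
If $P$ is tight, then $\partial P$ is homotopic in $\partial M^-$ to curves that meet $L_0$ in $\poly(g)|\chi(P)|$ points. The curves on cusps have total length at most $C_0|\chi(P)|$, for an absolute constant $C_0$.
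\end{lem}

\begin{proof}
Make the map transverse to $A$ and to the cusps in the interior of $M^-$. Minimise first the number of arcs and then the number of loops in the preimage. By tightness, the loops are essential in $P$, and the arcs are essential both in $P$ and in $A$. Cut $P$ along the preimage, and call the copies of the arcs \emph{sides}. The \emph{index} of a part is its Euler characteristic minus half its number of sides. The indices are non-positive and sum to $\chi(P)$. A part of index $\iota<0$ has at most $6|\iota|$ sides.

A part with sides and index zero is a rectangle. None lies in the guts, since its double would be an essential annulus in a hyperbolic manifold. If one lies in a filled core, its boundary runs monotonically around that core and is null-homotopic in it. Then $rp=2$, so the rectangle is adjacent to a part in the guts. Every arc is a side of a part in a filled core. So there are $O(|\chi(P)|)$ arcs, and this bounds the intersections with the central curves.

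Now let $P'$ be a part in the guts. If it is an annulus of index zero, its curves on $\partial P$ are parallel to $\partial A$ and contribute nothing. Otherwise triangulate it with $O(|\iota|)$ triangles and straighten them. Do this so that its boundary in $\Sigma$ is geodesic, and so that all else in its boundary, as well as any parabolic curve, lies deep in the ends. Then $P'$ has area $O(|\iota|)$.

Let $b$ be a curve of $\partial P$ on a cusp. By tightness, no other boundary curve is joined to $b$ inside the cusp. So the preimage of each horotorus contains a cycle homologous to $b$, and these cycles are disjoint for different $b$. By the coarea formula, the total length of such curves is $O(|\iota|)$.

Replace each geodesic of $L_0$ shorter than $1$ by a parallel curve of length $1$. The resulting curves lie in the thick part of the surface. Cover them by $\poly(g)$ discs of radius $\rho/2$, with $\rho$ as in Lemma~\ref{collar}. It suffices to bound the number of passages of $\partial P'$ through one such disc. Fix a passage and $t\in[3\rho/4,\rho]$. The passage meets the concentric hemisphere of radius $t$ in two points at distance at least $c\rho$. The arc in the preimage of the hemisphere that starts at one of them is homotopic into $\Sigma$. By tightness it is inessential, and as $\partial P'$ is geodesic it ends at the other point. So each passage contributes area at least $c\rho^2$, and there are $\poly(g)|\iota|$ passages.
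\end{proof}

We take $\ell_0=\max(7,2C_0)$. Lemma~\ref{tight} says nothing about the windows, which have no preferred geometry. We obtain one from the surrounding space.

Let $N$ be the complement in $\Sp$ of an open regular neighbourhood of the filled cores, of the curves of $L_0$ in the guts, and of the complementary regions at the cusps. It is toral. Let $\F\subseteq N$ consist of the bases of the windows, placed at mid-height, and of the pairs of pants into which $L_0$ cuts the geodesic boundary of the guts. We regard each window as a thin neighbourhood of its base. Up to collars, the components of $N-\F$ are the components of $H$ and the guts pieces.

A compressing disc for $\F$ lies on the side of $H$, and yields a meridian contained in a standard marking. In that case Lemma~\ref{key} holds. So we assume from now on that $\F$ is incompressible and that no curve of $L_0$ is a meridian. Then $\F$ has no closed component, and $L_0\ne\emptyset$. Also $N$ is irreducible, since spheres can be moved off $\F$.

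Let $N_1$ be the union of the thick parts of the hyperbolic pieces of $N$, and let $N_0$ be the closure of its complement. Call a connected subsurface of $\F$ \emph{large} if it does not lie in a disc, and has negative Euler characteristic after the discs bounded by its inessential boundary curves are added. The next lemma uses the classification of incompressible surfaces in Seifert manifolds, including the one-sided ones \cite{Fro}.

\begin{lem}\label{graph}
If $\F$ can be isotoped so that $N_0$ contains a large subsurface of the base of a window, then the second outcome of Lemma~\ref{key} holds.
\end{lem}

\begin{proof}
Cut $N_0$ along the JSJ tori and around the singular fibres. The pieces are solid tori and products of a planar surface with a circle. Among the positions of $\F$ as in the statement, take one that meets the boundaries of these pieces in the fewest curves. Exchanging a disc of $\F$ for another disc with the same boundary is an isotopy and keeps a large subsurface in $N_0$. So all the curves are essential in their tori, and $\F$ meets each piece in an incompressible surface without boundary-parallel annuli.

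Suppose that such a surface is boundary-compressible. The compressing arc on the torus must join a curve to itself from opposite sides, since otherwise we get a compressing disc or a boundary-parallel annulus. So the torus contains only one curve, and in a collar $T^2\times I$ the surface is the standard twice-punctured projective plane. We call this collar a \emph{layer} and split it off. After finitely many steps, the remaining surfaces are meridian discs in the solid tori, and are vertical annuli or horizontal in the products.

Euler characteristic is additive. So the base of the window has a large part that lies in a layer or is horizontal in a product. In the first case let $K$ be the layer. In the second case let $K$ be the product, together with the solid tori behind those boundary curves of the part that bound discs in $\F$. Such a curve is null-homotopic in $N$, so it is the meridian of one of these solid tori. As $\F$ is incompressible, it meets that solid torus in meridian discs. Hence $K$ is Seifert fibred and $\F\cap K$ is horizontal. In both cases $\F\cap K$ is an essential subsurface of $\F$ whose components have negative Euler characteristic.

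The pair $(K,\F\cap K)$ has a triangulation of size $\poly(g)$. For a layer this is clear. In the horizontal case, lift a cell structure with $O(g)$ cells from the base orbifold, which each sheet covers with degree at most $6g$. Extend it to a triangulation of $\F$ with $\poly(g)$ triangles. After a further polynomial subdivision, some standard marking $L$ is simplicial.

Let $U$ be a collar of $\Sigma$ together with a component of $K-\F$ adjacent to the window, with its annuli in $\partial K$ pushed slightly inwards. Adding $U$ replaces an essential subsurface of $\Sigma$ of Euler characteristic at most $-2$ by annuli, and affects only one component of $H$. So $\kappa$ decreases.
\end{proof}

We need two more quoted results.

\begin{fact}\label{minimal}
\begin{enumerate}[(a)]
\item An irreducible toral manifold with a hyperbolic piece has a metric of non-positive curvature with flat totally geodesic boundary. On any prescribed compact part of each hyperbolic piece it can be taken to be a constant multiple of the hyperbolic metric \cite{Leeb}.
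\item In an irreducible Riemannian 3-manifold with convex boundary, an incompressible surface whose components have non-empty boundary and negative Euler characteristic is isotopic, relative to its boundary, to an embedded minimal surface \cite{MSY,HS}.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Lemma~\ref{key}]
Fix a curve in $\partial N$ and in the interior of $H$ that is parallel to a curve of $L_0$. By Dehn's lemma it is not null-homotopic in $H$. A \emph{spanning disc} is a map of a disc to $\Sp$ with this boundary that is transverse to $\partial M^-$. Its \emph{curves} are the components of the preimage of $\partial M^-$. A curve is \emph{essential} if it is not null-homotopic in $\partial M^-$. A \emph{leaf} is an essential curve enclosing no other essential curve.

As $\partial M^-$ is $\pi_1$-injective in $M^-$, every leaf is null-homotopic in $H^+$. Every spanning disc has a leaf. Let $b\ge1$ be the least number of leaves of a spanning disc. We shall find a spanning disc that meets a standard marking in only $2^{\poly(g)}b$ points.

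\begin{sublem}\label{sub:disc}
There is a spanning disc whose curves meet $L_0$ in $\poly(g)b$ points, and whose curves on cusps have total length at most $C_0b$.
\end{sublem}

\begin{proof}
Let $\chi_-$ be the sum of $\max(0,-\chi)$ over the regions mapped to $M^-$. Start with a disc with $b$ leaves. Replace the subdisc inside an inessential curve by a disc in $\partial M^-$, pushed off to one side. This does not increase the number of leaves. Once all curves are essential, exactly $b$ regions are discs, and so $\chi_-\le b$.

Now take a spanning disc that minimises first $\chi_-$ and then the number of curves. It has no inessential curve, and we claim that its regions in $M^-$ are tight. A null-homotopic essential loop could be capped off, which removes curves. An essential arc homotopic into $\partial M^-$ could be pushed into $H^+$. This lowers $\chi_-$, or the number of curves if the region is an annulus. Apply Lemma~\ref{tight}.
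\end{proof}

Let $\sigma$ be this disc. An essential curve on a cusp that is null-homotopic in $H^+$ is longer than $\ell_0\ge2C_0$. So $\sigma$ has at most $b/2$ such curves.

\begin{sublem}\label{sub:windows}
Either the second outcome of Lemma~\ref{key} holds, or there are a standard marking $L$ and a spanning disc that meets $L$ in $2^{\poly(g)}b$ points and has at most $b/2$ leaves on cusps.
\end{sublem}

\begin{proof}
If there is no window, take $L=L_0$ and $\sigma$. If there is one and $N$ has no hyperbolic piece, apply Lemma~\ref{graph}. So give $N$ the metric of Fact~\ref{minimal}(a). Near $N_1$ we measure in the unscaled hyperbolic metric. Make $\partial\F$ geodesic and $\F$ minimal. By the Gauss--Bonnet theorem, $\F$ has area $O(g)$ near $N_1$.

Cover $N_1$ by embedded balls of bounded overlap and of radius about some small absolute constant. By the coarea formula we can choose the radii so that their boundary spheres meet the bases of the windows in a graph $\Gamma$ of length $O(g)$. Each complementary region of $\Gamma$ in a base lies in a ball or in $N_0$. One in a ball lies in a disc of $\F$, by incompressibility. If one in $N_0$ is large, apply Lemma~\ref{graph}.

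So we may assume that, up to discs, the complement of $\Gamma$ consists of annuli and M\"obius bands. The rest of the bases then has a spine in $\Gamma$ with $O(g)$ edges, after suppressing vertices of degree two. Hence the bases can be cut into pairs of pants and M\"obius bands by curves that run along each edge of $\Gamma$ at most $2^{\poly(g)}$ times. Let $L$ be the corresponding standard marking.

Make $\sigma$ transverse to $\partial N$. Remove the curves that are null-homotopic in $\partial N$, by replacing their subdiscs with discs near $\partial N$. This creates no intersections with $L_0$ and no curves on cusps. Now every disc among the regions cut out by $\partial N$ maps to the outside of $N$. It either meets $L_0$, or contains an essential curve on a cusp that is null-homotopic in $H^+$. So there are $\poly(g)b$ such discs. Therefore the regions mapped to $N$ have total Euler characteristic at least $-\poly(g)b$.

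Homotope these regions in $N$, keeping their boundaries in $\partial N$. The annuli can be moved into the Seifert pieces or a collar of $\partial N$, away from $N_1$. Triangulate each other region with $O(|\chi|)$ triangles, and replace these by ruled triangles with geodesic sides. As the curvature is non-positive, each has area at most $\pi$ near $N_1$. Reconnect the regions to the rest of $\sigma$ inside a collar of $\partial N$. The new disc has area $\poly(g)b$ near $N_1$, and is unchanged outside $N$.

Near $N_1$ the geometry is bounded. So there is a bounded number of vector fields with bounded derivatives that uniformly span each tangent space. Move the disc by the flow of a small random combination of them. The expected number of intersections with $\Gamma$ is at most a constant times the area times the length of $\Gamma$. So some such disc meets $\Gamma$ in $\poly(g)b$ points. As the windows are thin, it meets $L$ in $2^{\poly(g)}b$ points. Its curves on cusps are curves of the original $\sigma$.
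\end{proof}

The disc of Sublemma~\ref{sub:windows} has at least $b$ leaves, so at least $b/2$ of them lie on $\Sigma$. One of these meets $L$ in $2^{\poly(g)}$ points. It is essential in $\Sigma$ and null-homotopic in $H$. By the loop theorem in the form of \cite[Theorem 4.10]{Hem}, a meridian can be obtained from it by cutting and pasting at double points. This meridian meets $L$ no more often.
\end{proof}

\section{Boundaries of higher genus}\label{s:genus}

In this section we reduce Theorem~\ref{main} to Proposition~\ref{toral}. Let $M\subseteq\Sp$ have a marking $L$. Consider triangulated manifolds $W$ whose boundary consists of $\partial^+M$ and tori, such that $M\cup W$ embeds in $\Sp$. We require that $L$ is simplicial and that $\partial^+M$ has $O(g(M))$ triangles. Let $\cost(M,L)$ be the least size of such a $W$. It is finite, and is zero if $\partial^+M$ is empty.

\begin{prop}\label{cost}
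If a chunk $B$ has a triangulation of size $n$ in which the marking $L$ is simplicial, then $\cost(\hat B,L)\le\poly(n)$.
\end{prop}

We are allowed to drill curves out of $W$, so twists play no role here. Two triangulations of a pair of pants with $m$ triangles are related, up to an isotopy that may rotate the boundary, by $\poly(m)$ Pachner moves. So two triangulated manifolds can be glued along a surface on which the same marking is simplicial, after drilling out a parallel copy of the marking. The number of extra tetrahedra is polynomial in the number of triangles on the surface.

Consequently, suppose that $M'=M\cup U$, where $U$ contains a collar of $\partial^+M$. Suppose that $U$ minus a link has a triangulation of size $m$ in which $L$ and a marking $L'$ of $M'$ are simplicial. Then
\begin{equation}\label{glue}
\cost(M,L)\le\cost(M',L')+\poly(m).
\end{equation}

Lackenby and Yazdi \cite{LY} proved that two pants decompositions with $i(L,L')\le2^k$ are joined by $\poly(g,k)$ elementary moves. Each move is realised by a collar that has a triangulation of size $\poly(g)$ after its curves are drilled. So \eqref{glue} gives
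\begin{equation}\label{remark}
\cost(M,L)\le\cost(M,L')+\poly(g,k).
\end{equation}

An irreducible and boundary-irreducible chunk can be cut along tori into simple chunks and toral manifolds. This defines its guts, windows and standard markings. Real algebraic bounds were used for a purpose similar to the following by Scull \cite{Scu}.

\begin{lem}\label{algebra}
An irreducible and boundary-irreducible chunk with a triangulation of size $n$ has a standard marking of length $2^{\poly(n)}$.
\end{lem}

\begin{proof}
By Fact~\ref{normal}(c) the central curves are this short. By Lemma~\ref{cut} it suffices to treat one guts piece or window, with a triangulation of size $\poly(n)$.

Consider the homomorphisms from the fundamental group of the doubled guts to $SO(3,1)$, or from that of the window to $SO(2,1)$, that send peripheral elements to unipotents. With one matrix for each edge, they form a real algebraic set. It is defined by $\poly(n)$ equations of bounded degree and bounded integer coefficients in $\poly(n)$ variables. The holonomies of finite-volume hyperbolic structures form a union of connected components. For the guts this is local rigidity \cite{GR}. For the base of a window it holds because these holonomies form an open and closed set.

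Every component of such a set contains a point with coordinates at most $2^{2^{\poly(n)}}$ \cite{BR}. For this point, each edge is mapped to a path of length $2^{\poly(n)}$. Projecting to the boundary planes of the guts does not increase lengths. So the part of $\partial^+B$ in our piece maps to a hyperbolic surface with edges of length $2^{\poly(n)}$, by a map homotopic to the identity or to the bundle projection.

Bers's theorem gives a decomposition of this surface, orientable or not, by geodesics of length $\poly(n)$. They have collars of width $2^{-\poly(n)}$. So each edge crosses them $2^{\poly(n)}$ times, and their preimages contain the required curves.
\end{proof}

A simple chunk is \emph{tidy} if its guts have no interior closed geodesic shorter than $\eps$, and its cores that are solid tori have $p\le2$. Let $u(B)$ be the number of exceptional cores. By Fact~\ref{volume}(f) and Lemma~\ref{collar}, a tidy chunk has a triangulation of size $\poly(\vol(B),g,1/\eps)$ in which any given standard marking is simplicial. Here the half-tubes around short boundary geodesics are only collars, and gluings along annuli involve no twisting.

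\begin{lem}\label{tidy}
Let $B$ be a chunk with a triangulation of size $n$ in which $L$ is simplicial. Let $v\ge\vol(B)+g(B)$ and $\eps\le c(v+1)^{-3}$. Then there are tidy chunks $B_i$ with standard markings $L_i$ such that
\[
\cost(\hat B,L)\le\sum_i\cost(\hat B_i,L_i)+\poly(n,1/\eps)
\]
and $\sum\vol(B_i)\le\vol(B)+O((v+1)^2\eps)$. Moreover $\sum g(B_i)\le g(B)$ and $\sum\kappa(B_i)\le\kappa(B)$, and the last inequality is strict if $\partial^+B$ is compressible. If $B$ is simple, then there is only one $B_i$, and $u(B_i)=u(B)$.
\end{lem}

\begin{proof}
{\bf Spheres.} Cut along the spheres of a prime decomposition and cap them off. Embeddings of the summands combine by connected sum. So by Lemma~\ref{cut} we may assume that $B$ is irreducible.

{\bf Discs.} Cut along the discs of Fact~\ref{normal}(b). By Lemmas~\ref{cut} and~\ref{algebra}, the resulting chunks have standard markings that have length $2^{\poly(n)}$ when viewed on $\partial B$. Extend these curves and the essential boundaries of the discs to a marking of length $2^{\poly(n)}$. Pass from $L$ to this marking by \eqref{remark}.

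We undo the cuts one at a time. If a disc separates, we take embeddings of its two sides and form the connected sum of the two 3-spheres at the copies of the disc. If it does not separate, its two copies lie on the same boundary component. This is because each complementary region of a connected submanifold of $\Sp$ has connected boundary. So we can restore the 1-handle inside a collar of that component. Either operation takes place in a collar and adds $\poly(g)$ to the cost.

{\bf Tori.} Cut along tori into simple chunks $B_1,B_2,\dots$ and toral manifolds. The manifold $\hat B_1$ is the whole sphere except for the regions behind $\partial^+B_1$. Re-embed it together with a cheapest $W_1$. Form $\hat B_2$ in this new sphere, where it contains $B_1\cup W_1$. Re-embed it together with a cheapest $W_2$, and so on. This bounds the cost by the sum of the costs.

{\bf Drilling.} Drill out the central curve of each core that is a solid torus with $p\ge3$. Drill the guts as in Lemma~\ref{drill}. This changes neither $\hat B_i$ nor $u(B_i)$. After each round, Fact~\ref{volume}(f) gives a triangulation of size $\poly(v,1/\eps)$ in which the previous standard marking is simplicial. So Lemma~\ref{algebra} and \eqref{remark} pass to a new standard marking at polynomial cost.

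The statements about volume follow from Fact~\ref{volume}(a) and Lemma~\ref{drill}. Compressing $\partial^+B$ lowers $\kappa$.
\end{proof}

\begin{lem}\label{step}
Let $B$ be tidy with a standard marking $L$, and let $\eps\le c/g$. Then there is a connected $B'\supseteq B$ in $\Sp$, with a triangulation of size $\poly(\vol(B),g,1/\eps)$ and a simplicial marking $L'$, such that
\[
\cost(\hat B,L)\le\cost(\hat B',L')+\poly(g).
\]
Moreover $g(B')\le g(B)$, $\kappa(B')\le\kappa(B)$, and one of the following holds.
\begin{enumerate}
\item $\vol(B')\le\vol(B)-\delta/2$.
\item $\vol(B')\le\vol(B)+\poly(g)$, and either $\kappa(B')<\kappa(B)$ or $\partial^+B'$ is compressible.
\item $B'$ is simple, $\vol(B')\le\vol(B)$ and $u(B')<u(B)$.
\end{enumerate}
\end{lem}

\begin{proof}
If there is a short cusp, add its solid torus. Then outcome 1 holds by Fact~\ref{volume}(c).

If there is an exceptional core, fill it. The filled core has $p\le2$, so it has a small triangulation. The volume does not increase. If $p=0$, or if $rp=1$ and the neighbouring part is a window, then $\partial^+B'$ is compressible. If $rp=2$, the guts are unchanged and outcome 3 holds. In the remaining case $rp=1$ and the neighbouring part lies in the guts. The effect on the double of that part is a Dehn filling. If its slope has length at most $\ell_0$, outcome 1 holds. Otherwise the filled double is hyperbolic by the $2\pi$-theorem and geometrisation, and outcome 3 holds.

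So we may apply Lemma~\ref{key}. It gives a standard marking $L_1$. In the guts, $L$ and $L_1$ meet in $2^{\poly(g)}$ points by the collar lemma. In the base of a window, a homeomorphism fixing the boundary reduces their intersections to $\poly(g)$ \cite{Untangle}. It extends to a homeomorphism of $\hat B$, which does not change the cost. So by \eqref{remark} we may assume that $L=L_1$.

The manifold $DB-L$ is glued along tori from the doubled guts minus $L$ and from graph manifolds. So Fact~\ref{volume}(e) gives
\begin{equation}\label{pared}
\vol(DB-L)\le2\vol(B)+O(g^2).
\end{equation}
If a curve of $L$ is a meridian, attach a 2-handle along it. The double of the result is a Dehn filling of $DB-L$, so outcome 2 holds.

Assume now that no curve of $L$ is a meridian. In the first outcome of Lemma~\ref{key}, extend the meridian to a marking that meets $L$ in $2^{\poly(g)}$ points. Let $U$ consist of the collars for the elementary moves of \cite{LY} and a 2-handle along the meridian. In both outcomes of Lemma~\ref{key} we thus have $U\subseteq H$ that lowers $\kappa$. After drilling a link, which includes a parallel copy of $L$, it becomes a manifold $U^\circ$ with a triangulation of size $\poly(g)$. Put $B'=B\cup U^\circ$. The cost inequality is \eqref{glue}.

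To bound the volume, remove both copies of $L$ from $DB'$. The pairs of pants of the two copies of $\Sigma-L$ are incompressible in $B$. They are incompressible in the double of $U^\circ$, as it retracts to $U^\circ\subseteq H$. By Fact~\ref{volume}(a) and (b) and by \eqref{pared},
\[
\vol(DB')\le\vol(DB-L)+\poly(g)\le2\vol(B)+\poly(g).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cost}]
Let $g=g(B)=O(n)$. Choose $K=\poly(g)$ so that $K-1$ bounds the increase of volume in Lemma~\ref{step}, and let $\eta=\delta/(8g)$. For a tidy chunk $Y$ put
\[
\Phi(Y)=\vol(Y)+K\kappa(Y)+\eta\,u(Y).
\]
Chunks whose values of $g$ sum to at most $g$ have at most $2g$ cores in total. So the last terms sum to at most $\delta/4$.

Let $v=2n+(K+1)(g+1)+1$. Choose $\eps=1/\poly(n)$ so small that Lemma~\ref{tidy} applies with this $v$ and raises the volume by at most $\eta/2$. Applied to $B$, it gives tidy chunks with $\sum\Phi\le2n+Kg+1$.

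Given a tidy chunk $Y$ with $\Phi(Y)\le2n+Kg+1$ and $g(Y)\le g$, apply Lemma~\ref{step} and then Lemma~\ref{tidy}. If $\partial^+$ becomes empty, no chunk remains. In each of the three outcomes, the new tidy chunks $Y_i$ satisfy
\[
\sum_i\Phi(Y_i)\le\Phi(Y)-\eta/2 .
\]
The cost of $\hat Y$ exceeds the sum of their costs by at most some fixed $q=\poly(n)$. Here $q$ does not grow along the way, since each triangulation is rebuilt from the geometry. By induction, the cost of $\hat Y$ is at most $2q\,\Phi(Y)/\eta$. This is $\poly(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The second condition clearly implies the first. Let $C$ embed in 3-space. We may assume that the embedding is piecewise linear \cite{Bing,Pap}. By taking connected sums of spheres at the end, we may assume that $C$ is connected.

A regular neighbourhood of $C$ consists of one ball for each simplex, glued according to the embeddings of the link graphs in 2-spheres. So it has a triangulation of size $\poly(n)$ containing a subdivision of $C$. Cap off its boundary spheres to get $B$.

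If $B$ is not toral, subdivide so that a marking is simplicial, and let $W$ be given by Proposition~\ref{cost}. After drilling a copy of the marking, $B\cup W$ is a toral manifold that embeds in $\Sp$. It has a triangulation of size $\poly(n)$ containing a subdivision of $C$. In either case Proposition~\ref{toral} extends the triangulation to $\Sp$. Two barycentric subdivisions make it simplicial.
\end{proof}

\section{Concluding remarks}

The proof applies equally to triangulated 3-manifolds: if one of size $n$ embeds in $\Sp$, then a subdivision extends to a triangulation of $\Sp$ of size $\poly(n)$. It is necessary to allow a change of the embedding, as a circle can be knotted arbitrarily. Since recognition of the 3-sphere is in NP \cite{Iva,Sch}, the sphere in Theorem~\ref{main} also serves as a certificate of embeddability that can be checked in polynomial time.

We have not tried to optimise the polynomials, and their degrees are large. Are the two numbers in Theorem~\ref{complexity} within a constant factor of each other? What is the least possible degree in Theorem~\ref{main}? Finally, if $C$ embeds in a closed 3-manifold $M$, does a subdivision of $C$ extend to a triangulation of $M$ of size polynomial in $n$ and $\Delta(M)$?

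\begin{thebibliography}{99}\small

\bibitem{Ada} C. Adams. Thrice-punctured spheres in hyperbolic 3-manifolds. \emph{Trans. Amer. Math. Soc.} 287, 1985.
\bibitem{AP} K. Adiprasito and Z. Pat\'akov\'a. A higher-dimensional version of F\'ary's theorem. Preprint, 2024.
\bibitem{Ago} I. Agol. Bounds on exceptional Dehn filling. \emph{Geom. Topol.} 4, 2000.
\bibitem{AL} I. Agol and Y. Liu. Presentation length and Simon's conjecture. \emph{J. Amer. Math. Soc.} 25, 2012.
\bibitem{Bas} A. Basmajian. Tubular neighborhoods of totally geodesic hypersurfaces in hyperbolic manifolds. \emph{Invent. Math.} 117, 1994.
\bibitem{BR} S. Basu and M.-F. Roy. Bounding the radii of balls meeting every connected component of semi-algebraic sets. \emph{J. Symbolic Comput.} 45, 2010.
\bibitem{Bing} R. H. Bing. An alternative proof that 3-manifolds can be triangulated. \emph{Ann. of Math.} 69, 1959.
\bibitem{Bri} M. Bridgeman. Bounds on volume increase under Dehn drilling operations. \emph{Proc. London Math. Soc.} 77, 1998.
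\bibitem{Bus} P. Buser. \emph{Geometry and spectra of compact Riemann surfaces}. Birkh\"auser, 1992.
\bibitem{Car} J. Carmesin. Embedding simply connected 2-complexes in 3-space I. A Kuratowski-type characterisation. arXiv:1709.04642.
\bibitem{Cha} J. C. Cha. A topological approach to Cheeger--Gromov universal bounds for von Neumann $\rho$-invariants. \emph{Comm. Pure Appl. Math.} 69, 2016.
\bibitem{CO} J. C. Cha and K. Orr. $L^2$-signatures, homology localization, and amenable groups. \emph{Comm. Pure Appl. Math.} 65, 2012.
\bibitem{COT} T. Cochran, K. Orr and P. Teichner. Structure in the classical knot concordance group. \emph{Comment. Math. Helv.} 79, 2004.
\bibitem{Fox} R. H. Fox. On the imbedding of polyhedra in 3-space. \emph{Ann. of Math.} 49, 1948.
\bibitem{Fro} C. Frohman. One-sided incompressible surfaces in Seifert fibered spaces. \emph{Topology Appl.} 23, 1986.
\bibitem{FPS} D. Futer, J. Purcell and S. Schleimer. Effective bilipschitz bounds on drilling and filling. \emph{Geom. Topol.} 26, 2022.
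\bibitem{GR} H. Garland and M. S. Raghunathan. Fundamental domains for lattices in ($\mathbb R$-)rank 1 semisimple Lie groups. \emph{Ann. of Math.} 92, 1970.
\bibitem{HS} J. Hass and P. Scott. The existence of least area surfaces in 3-manifolds. \emph{Trans. Amer. Math. Soc.} 310, 1988.
\bibitem{Hem} J. Hempel. \emph{3-Manifolds}. Princeton University Press, 1976.
\bibitem{HK} C. Hodgson and S. Kerckhoff. The shape of hyperbolic Dehn surgery space. \emph{Geom. Topol.} 12, 2008.
\bibitem{Iva} S. V. Ivanov. Recognizing the 3-sphere. \emph{Illinois J. Math.} 45, 2001.
\bibitem{Jac} A. Jackson. Minimal triangulation size of Seifert fibered spaces with boundary. Preprint, 2023.
\bibitem{JO} W. Jaco and U. Oertel. An algorithm to decide if a 3-manifold is a Haken manifold. \emph{Topology} 23, 1984.
\bibitem{JT} W. Jaco and J. Tollefson. Algorithms for the complete decomposition of a closed 3-manifold. \emph{Illinois J. Math.} 39, 1995.
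\bibitem{KR} T. Kobayashi and Y. Rieck. A linear bound on the tetrahedral number of manifolds of bounded volume (after J\o rgensen and Thurston). \emph{Contemp. Math.} 560, 2011.
\bibitem{Lword} M. Lackenby. Word hyperbolic Dehn surgery. \emph{Invent. Math.} 140, 2000.
\bibitem{Lhandle} M. Lackenby. Attaching handlebodies to 3-manifolds. \emph{Geom. Topol.} 6, 2002.
\bibitem{Lcert} M. Lackenby. The efficient certification of knottedness and Thurston norm. \emph{Adv. Math.} 387, 2021.
\bibitem{LP1} M. Lackenby and J. Purcell. The triangulation complexity of fibred 3-manifolds. \emph{Geom. Topol.} 28, 2024.
\bibitem{LP2} M. Lackenby and J. Purcell. The triangulation complexity of elliptic and sol 3-manifolds. \emph{Math. Ann.} 390, 2024.
\bibitem{LY} M. Lackenby and M. Yazdi. Bounds for the number of moves between pants decompositions, and between triangulations. arXiv:2401.14233.
\bibitem{Leeb} B. Leeb. 3-manifolds with(out) metrics of nonpositive curvature. \emph{Invent. Math.} 122, 1995.
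\bibitem{Lit} R. Litherland. Signatures of iterated torus knots. \emph{Lecture Notes in Math.} 722, 1979.
\bibitem{MSTW} J. Matou\v sek, E. Sedgwick, M. Tancer and U. Wagner. Embeddability in the 3-sphere is decidable. \emph{J. ACM} 65, 2018.
\bibitem{Untangle} J. Matou\v sek, E. Sedgwick, M. Tancer and U. Wagner. Untangling two systems of noncrossing curves. \emph{Israel J. Math.} 212, 2016.
\bibitem{Mat} S. Matveev. \emph{Algorithmic topology and classification of 3-manifolds}. Springer, 2003.
\bibitem{MSY} W. Meeks, L. Simon and S.-T. Yau. Embedded minimal surfaces, exotic spheres, and manifolds with positive Ricci curvature. \emph{Ann. of Math.} 116, 1982.
\bibitem{MRST} A. de Mesmay, Y. Rieck, E. Sedgwick and M. Tancer. Embeddability in $\mathbb R^3$ is NP-hard. \emph{J. ACM} 67, 2020.
\bibitem{Mij} A. Mijatovi\'c. Triangulations of fibre-free Haken 3-manifolds. \emph{Pacific J. Math.} 219, 2005.
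\bibitem{Pap} C. Papakyriakopoulos. A new proof for the invariance of the homology groups of a complex (in Greek). \emph{Bull. Soc. Math. Gr\`ece} 22, 1946.
\bibitem{RY} Y. Rieck and Y. Yamashita. Cosmetic surgery and the link volume of hyperbolic 3-manifolds. \emph{Algebr. Geom. Topol.} 16, 2016.
\bibitem{Sch} S. Schleimer. Sphere recognition lies in NP. \emph{Proc. Sympos. Pure Math.} 82, 2011.
\bibitem{Scu} J. Scull. The homeomorphism problem for hyperbolic manifolds I. Preprint, 2021.
\bibitem{Soma} T. Soma. The Gromov invariant of links. \emph{Invent. Math.} 64, 1981.
\bibitem{Th} W. Thurston. \emph{The geometry and topology of three-manifolds}. Princeton lecture notes, 1979.

\end{thebibliography}
\end{document}
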